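\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=true]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gP}{\mathfrak{g}_P}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The count of solutions to the Vafa--Witten equations\\
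on closed four-manifolds depends on the metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Vafa--Witten equations on a closed oriented four-manifold have index zero,
and one has hoped that the signed count of their solutions is an invariant of
the smooth structure when $b^+>1$. We show that it is not. We construct a
four-manifold with $b^+=3$, an $SO(3)$-bundle over it, and a path of Einstein
metrics such that the moduli space is empty on the first half of the path, and
consists of two non-degenerate solutions of the same sign on the second half.
Neither reducible connections nor bubbling occur anywhere along the path. At the
midpoint the extra field is unbounded, and its rescaled limit is a branched
$\Z/2$ harmonic self-dual two-form.
\end{abstract}

\section{Introduction}

Vafa and Witten \cite{VW} tested S-duality by means of a twisted $N=4$
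Yang--Mills theory, whose partition function formally counts, with signs, the
solutions to a system of elliptic equations on a four-manifold. When all the
solutions are regular instantons, this count is the Euler characteristic of the
instanton moduli space. In general there are other solutions, and these are
supposed to restore the independence of the metric which the Euler
characteristic alone cannot be expected to have. For projective surfaces, Tanaka
and Thomas \cite{TT} defined deformation invariants by localizing with respect
to a $\C^*$-action. For general four-manifolds, it has been a basic question
whether counting solutions gives an invariant; see \cite[\S 1]{TT} and the survey
\cite{GKMT}.

Let $(X,g)$ be a closed oriented Riemannian four-manifold, and let $P\to X$ be a
principal $SO(3)$-bundle with adjoint bundle $\gP$. The unknowns are a
connection $A$ on $P$, a self-dual two-form $B\in\Omega^+(X,\gP)$ and a section
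$\Gamma\in\Omega^0(X,\gP)$, and the \emph{Vafa--Witten equations} are
\begin{equation}\label{eq:VW}
d_A\Gamma+d_A^*B=0,\qquad
F_A^++\frac18[B.B]+\frac12[B,\Gamma]=0 .
\end{equation}
Our notation is that of \cite{Ta1}. We write $\cM(P,g)$ for the set of solutions
modulo the automorphism group of $P$. We call $g$ \emph{regular} for $P$ if
$\cM(P,g)$ is finite and every solution is non-degenerate and has trivial
stabilizer. Each solution then has a sign, as we recall in Section~\ref{sec:eq},
and we denote the sum of the signs by $n(P,g)$.

To compare $n(P,g)$ for two metrics one needs compactness. Mares \cite{Ma}
proved an Uhlenbeck-type theorem for sequences with $\|B\|_{L^2}$ bounded.
Tanaka \cite{Ta1} showed that this bound holds if the curvature does not
concentrate and the limiting connection is not \emph{locally reducible}, that is,
preserves no real line subbundle of $\gP$. Taubes \cite{T1} treated arbitrary
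sequences: if $\|B_i\|_{L^2}\to\infty$, then a subsequence of
$B_i/\|B_i\|_{L^2}$ converges, in a suitable sense, to a \emph{$\Z/2$ harmonic
self-dual two-form}. This is a closed self-dual two-form which is defined up to
sign outside a closed set of dimension at most two. Divergent sequences are
known to exist on K\"ahler surfaces and on products of a circle with a
three-manifold, and also after adding a mass term; see \cite{Ch,T2}. These results
leave open whether the divergence can change the count between two metrics at
which the count is defined. We show that it can.

\begin{theorem}\label{th:main}
There exist a closed oriented smooth four-manifold $X$ with $\pi_1(X)=\Z/2$,
$b^+(X)=3$ and $b^-(X)=18$, a principal $SO(3)$-bundle $P\to X$ with
$p_1(P)=-6$, and a smooth path $\{g_t\}_{t\in[-1,1]}$ of Einstein metrics on $X$
with the following properties.
\begin{enumerate}
\item If $t<0$, then $\cM(P,g_t)$ is empty.
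\item If $t>0$, then $\cM(P,g_t)$ consists of exactly two points. Both have
$B=\Gamma=0$, both are non-degenerate, and their signs are equal.
\item The space $\cM(P,g_0)$ contains pairwise distinct points $[A_r,B_r,0]$,
indexed by $r\in\R$, with $\|B_r\|_{L^2}\geq c|r|$ for a constant $c>0$.
\item For every $t$, no solution on $P$ has a locally reducible connection, and
$\cM(P',g_t)$ is empty for each $SO(3)$-bundle $P'$ with $w_2(P')=w_2(P)$ and
$p_1(P')>p_1(P)$.
\end{enumerate}
\end{theorem}

The bundles $P'$ in item 4 are those on which an Uhlenbeck limit with bubbles
would live. So item 4 excludes both of the phenomena that cause trouble in
Donaldson theory.

\begin{corollary}\label{cor:count}
The signed count of solutions to the Vafa--Witten equations is not an invariant
of $(X,P)$, even when $b^+(X)>1$. In Theorem \ref{th:main}, the metrics $g_{-1}$
and $g_1$ are both regular, and
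\[ n(P,g_{-1})=0,\qquad n(P,g_1)=\pm2 . \]
\end{corollary}

The sign $\pm$ is an overall convention. Note that for both metrics every
solution is a regular instanton, and the instanton moduli space is compact. Thus
the Euler characteristic of that space depends on the metric even in the
situation which is most favourable to the argument of Vafa and Witten.

The failure of compactness cannot be avoided by choosing a better path.

\begin{corollary}\label{cor:path}
Let $\{g'_s\}_{s\in[0,1]}$ be any smooth path of metrics from $g_{-1}$ to $g_1$,
along which $P$ carries no locally reducible anti-self-dual connection. Then the
parametrized moduli space $\bigcup_s\{s\}\times\cM(P,g'_s)$ is not compact.
\end{corollary}

\begin{remark}
Our manifold is not simply-connected, and our metrics are locally K\"ahler. We do
not know whether all metrics close to $g_{\pm1}$ are regular. What Corollary
\ref{cor:count} excludes is an invariant which equals the signed count whenever
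that count is defined. It leaves room for an invariant which includes a
correction term from infinity, and shows that such a term would be non-zero at
some regular metrics.
\end{remark}

The manifold $X$ is the quotient of a double plane, branched along a curve of
degree eight, by a free anti-holomorphic involution. The solutions on $X$ are the
real points of a moduli space of Higgs bundles on the double plane. For $t\ne0$
we determine this moduli space completely. It consists of two reduced points,
which are real if $t>0$ and complex conjugate if $t<0$. There is no conflict
with \cite{TT}, since the circle action used there does not descend to $X$.

Several ingredients have earlier sources. The description of instantons on such
quotients by real holomorphic bundles is due to Wang \cite{Wa}. The construction
of conic bundles on double planes from symmetric matrices of forms is well
known; see \cite{Be,vG,IOOV,APS}. Our uniqueness proof starts from a
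Riemann--Roch argument of the kind used by Mukai \cite{Mu} for rigid bundles on
K3 surfaces. In dimension three, the dependence on parameters of the count of
Seiberg--Witten monopoles with several spinors was studied by Doan \cite{Do} and
by Doan and Walpuski \cite{DW}.

Section \ref{sec:eq} recalls the signs and describes solutions on quotients of
K\"ahler surfaces. Section \ref{sec:main} deduces the results above from an
algebro-geometric statement, Theorem \ref{th:alg}, which is proved in Section
\ref{sec:alg}. A genericity argument is deferred to Appendix \ref{app}.

We close this section with the finite-dimensional picture behind the example; it
is not used in the proofs. Suppose that a pair of instantons is born at $t=0$,
with Kuranishi model $z^2=t$. The Vafa--Witten equations are then modelled on the
critical points of
\[ b\,(z^2-t)-\tfrac13\,\mu\, b^3 , \]
where $b$ is a coordinate on the obstruction space and the cubic term comes from
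$[B.B]$. If $\mu>0$, the critical points are $(z,b)=(\pm\sqrt t,0)$ for $t>0$ and
$(0,\pm\sqrt{-t/\mu})$ for $t<0$. The Hessian determinants at all of them are
negative, so the count does not change. If $\mu=0$, however, there are no
critical points for $t<0$, and there is a whole line of them at $t=0$. On a
K\"ahler surface the Hitchin--Kobayashi correspondence makes the problem linear
in the extra field, which is the case $\mu=0$. But there $t$ is a complex
parameter, and one can go around $t=0$. Dividing by an anti-holomorphic
involution keeps the linearity and makes $t$ real.

\section{The Vafa--Witten equations on quotients of K\"ahler surfaces}
\label{sec:eq}

On a closed manifold, every solution to \eqref{eq:VW} satisfies
\begin{equation}\label{eq:split}
d_A\Gamma=0,\quad [B,\Gamma]=0,\quad d_A^*B=0,\quad F_A^++\tfrac18[B.B]=0,
\end{equation}
by \cite[Th.~2.1.1]{Ma}. If $A$ is not locally reducible, then $\Gamma=0$ and the
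stabilizer of $A$ is trivial.

\paragraph{Linearization and signs.}
Let $L_{(A,B,\Gamma)}$ be the linearization of \eqref{eq:VW} together with the
Coulomb gauge condition. It is an elliptic operator of index zero, and a solution
is \emph{non-degenerate} if this operator is invertible. Up to the signs of its
components,
\[ L_{(A,0,0)}=D_A\oplus D_A^*,\qquad
D_A:=d_A^*\oplus d_A^+:\Omega^1(X,\gP)\to\Omega^0(X,\gP)\oplus\Omega^+(X,\gP). \]
The determinant line of $D_A\oplus D_A^*$ is $\det D_A\otimes(\det D_A)^*$, which
has a canonical orientation. Scaling $(B,\Gamma)$ to zero carries this to an
orientation of $\det L_{(A,B,\Gamma)}$, which is gauge-invariant and continuous in
the configuration and the metric. The space of metrics and configurations is
connected, so there is just one other such orientation, namely the opposite one.
The \emph{sign} of a non-degenerate solution compares the chosen orientation with
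the tautological one on the determinant line of an invertible operator. The
following observation goes back to \cite[\S 2]{VW}.

\begin{lemma}\label{lem:sign}
Any two non-degenerate solutions on $P$ with $B=\Gamma=0$ have the same sign.
\end{lemma}

\begin{proof}
Join the two connections by a path $A_s$. The operators $D_{A_s}$ have index zero
and are invertible at the two ends. Transport along the path multiplies the
tautological orientation of $\det D_{A_s}$ by some $\epsilon=\pm1$, and that of
$\det D_{A_s}^*$ by the same $\epsilon$. The relative sign of the two solutions is
therefore $\epsilon^2=1$.
\end{proof}

\paragraph{Orthogonal bundles.}
Let $S$ be a compact K\"ahler surface with K\"ahler form $\omega$ and canonical
bundle $K_S$. An \emph{orthogonal bundle} is a holomorphic vector bundle $V$ with
a non-degenerate holomorphic symmetric bilinear form $\langle\,,\rangle$. It is an
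\emph{$SO(n,\C)$-bundle} if it has rank $n$ and is equipped with a holomorphic
section $\vol$ of $\Lambda^nV$ with $\langle\vol,\vol\rangle=1$. An isometry
between $SO(3,\C)$-bundles preserves $\vol$ after multiplication by $\pm1$. We
identify an $SO(3,\C)$-bundle with its adjoint bundle by the cross product.

A \emph{compact form} of $V$ is a smooth real subbundle $V_\R$, with
$V=V_\R\otimes\C$, on which the bilinear form is positive definite. It determines
a conjugation $\kappa$ and a Hermitian metric $\langle u,\kappa v\rangle$, whose
Chern connection preserves $V_\R$. Compact forms are the sections of a fibre
bundle with contractible fibre $O(n,\C)/O(n)$. We put $w_2(V):=w_2(V_\R)$, and
note that $p_1(V_\R)=-c_2(V)$.

\paragraph{The equations on a K\"ahler surface.}
We use two known results. Write $B=\beta+\bar\beta+\gamma\omega$, where $\beta$
is a $(2,0)$-form with values in $V=\gP\otimes\C$ and $\gamma\in\Omega^0(S,\gP)$.

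\begin{theorem}[{\cite[Th.~7.1.2]{Ma}}; see also {\cite[\S 1.2]{TT}}]\label{th:K}
For every solution on $S$, the sections $\gamma$ and $\Gamma$ are parallel and
$F_A^{0,2}=0$. When $\gamma=\Gamma=0$, the equations \eqref{eq:VW} are equivalent
to
\begin{equation}\label{eq:K}
F_A^{0,2}=0,\qquad\bar\partial_A\beta=0,\qquad
\sqrt{-1}\,\Lambda F_A+[\phi,\phi^*]=0 .
\end{equation}
Here $\phi\in\Omega^0(\mathrm{End}\,V\otimes K_S)$ is a fixed positive multiple of
$\ad\beta$, and the factors $K_S$ in the bracket are contracted by the metric.
\end{theorem}

\begin{theorem}[\cite{D} for $\phi=0$; \cite{AG,Ta2}]\label{th:HK}
Let $V$ be a slope-stable vector bundle of degree zero on $S$, and let
$\phi\in H^0(\mathrm{End}\,V\otimes K_S)$. Then there is a Hermitian metric on
$V$, unique up to a constant factor, which satisfies the last equation of
\eqref{eq:K}.
\end{theorem}

\paragraph{Real structures.}
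Suppose now that $\tau$ is an anti-holomorphic isometric involution of $S$ without
fixed points. It preserves the orientation, so $X=S/\tau$ is an oriented
Riemannian four-manifold. A \emph{real structure} on an orthogonal bundle $V$ is
an anti-holomorphic involution $\hat\tau$ of $V$ which covers $\tau$, is
antilinear on the fibres, and satisfies
$\langle\hat\tau u,\hat\tau v\rangle=\overline{\langle u,v\rangle}$. For an
$SO(n,\C)$-bundle we also ask that it fix $\vol$. The $\hat\tau$-invariant compact
forms are the sections of a bundle over $X$ with contractible fibres. Hence they
exist, and the real vector bundle
\[ V_X:=V_\R/\hat\tau\longrightarrow X \]
is independent of the choice up to isomorphism. It is oriented if $V$ is an
$SO(n,\C)$-bundle. A real structure also induces an antilinear involution of
$H^0(V\otimes K_S)$.

\begin{proposition}\label{prop:dict}
Suppose that $S$ is simply-connected, and let $\tilde w\in H^2(S;\Z/2)$. Assume
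that every $SO(3,\C)$-bundle with $w_2=\tilde w$ is stable as a vector bundle.
Then pulling back to $S$ gives a bijection between the isomorphism classes of
\begin{itemize}
\item[a)] solutions to \eqref{eq:VW} on $SO(3)$-bundles $P\to X$ such that
$w_2(P)$ pulls back to $\tilde w$, and
\item[b)] pairs $(V,\beta)$, with $V$ an $SO(3,\C)$-bundle with $w_2(V)=\tilde w$
and $\beta\in H^0(V\otimes K_S)$, which admit a real structure fixing $\beta$.
\end{itemize}
Under this bijection $\gP\cong V_X$, the form $B$ pulls back to $\beta+\bar\beta$,
the connection is not locally reducible, and $\Gamma=0$. If $H^i(V)=0$ for all
$i$, then $\beta=0$ and the solution is non-degenerate.
\end{proposition}

\begin{proof}
By stability, the bundles $V$ in question have $H^0(V)=0$, and their only
automorphism as $SO(3,\C)$-bundles is the identity. In particular each has at most
one real structure.

Pull back a solution on $X$. By Theorem \ref{th:K}, it defines a holomorphic
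structure on $V=\gP\otimes\C$. Parallel sections of $V$ are holomorphic, so they
vanish. Thus $\gamma=\Gamma=0$, and since $S$ is simply-connected the connection
is not locally reducible. The antilinear extension of the deck transformation of
$\gP$ is a real structure which fixes $\beta$.

Conversely, let $(V,\beta)$ be as in b), and let $h$ be the metric of Theorem
\ref{th:HK}. The trace of the equation shows that $|\vol|_h$ is constant; we
normalize it to be $1$. As $\phi$ is skew, the bilinear form identifies
$(V,\phi)$ with $(V^\vee,-\phi^T)$. The dual metric solves the equation for the
latter pair, so by uniqueness the bilinear form is an isometry $V\to V^\vee$. This
means that $h$ comes from a compact form. By uniqueness again, that compact form
is $\hat\tau$-invariant. The Chern connection and $\beta+\bar\beta$ thus descend
to a solution on $V_X$. The two constructions are mutually inverse on isomorphism
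classes, because both $h$ and $\hat\tau$ are determined by $(V,\beta)$.

Finally, suppose that $H^i(V)=0$ for all $i$. Then $\beta=0$ by Serre duality. On
$S$, the kernel of $D_A$ is $H^1(V)$, and its cokernel is the sum of $H^2(V)$ and
two copies of the space of parallel sections \cite[\S 6.4]{DK}. So $D_A$ is
invertible on $S$, and hence on $X$.
\end{proof}

\section{Proof of Main Theorem \ref{th:main}}\label{sec:main}

Let $f$ be a form of degree eight in $x_0,x_1,x_2$ which defines a smooth curve
$C\subset\PP^2$. The associated \emph{double octic} is the surface
\[ \pi:S=\{y^2=f\}\longrightarrow\PP^2 \]
in the total space of $\cO_{\PP^2}(4)$. We write $\cO(1)$ also for the pull-back
of the hyperplane bundle, and $H$ for its first Chern class. The surface $S$ is
simply-connected, and
\[ K_S=\cO(1),\quad H^2=2,\quad\pi_*\cO_S=\cO\oplus\cO(-4),\quad\chi(\cO_S)=4 . \]
Its Euler characteristic is $46$ and its signature is $-30$. If $f$ has real
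coefficients and is negative on $\R^3\setminus0$, then
$\tau(x,y)=(\bar x,\bar y)$ is an anti-holomorphic involution of $S$ without fixed
points.

\begin{theorem}\label{th:alg}
There is a smooth family $\{S_t\}_{t\in[-1,1]}$ of double octics, defined by real
forms $f_t$ that are negative on $\R^3\setminus0$, with the following properties.
Identify all the quotients $S_t/\tau$ with one manifold $X$ by a trivialization of
the family. Then there is a class $w\in H^2(X;\Z/2)$, with pull-back $\tilde w$,
such that the following hold.
\begin{enumerate}
\item[a)] For every $t$, every $SO(3,\C)$-bundle $V$ on $S_t$ with
$w_2(V)=\tilde w$ is stable and has $c_2(V)\geq6$. Moreover, $V$ has no non-zero
isotropic rational section.
\item[b)] If $t\neq0$, there are exactly two such bundles with $c_2=12$, up to
isomorphism. They are denoted by $V_t^+$ and $V_t^-$, and $H^i(V_t^\pm)=0$ for all
$i$.
\item[c)] If $t<0$, neither of $V_t^\pm$ has a real structure. If $t>0$, both have
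one, and $w_2((V_t^\pm)_X)=w$.
\item[d)] On $S_0$ there is an $SO(3,\C)$-bundle $V_0$ with a real structure such
that $c_2(V_0)=12$, $w_2((V_0)_X)=w$ and $H^0(V_0\otimes K_{S_0})\neq0$.
\end{enumerate}
\end{theorem}

\noindent{\it Proof of Theorem \ref{th:main}, assuming Theorem \ref{th:alg}.}
The manifold $X$ has fundamental group $\Z/2$, Euler characteristic $23$ and
signature $-15$, so $b^+=3$ and $b^-=18$. As $K_{S_t}$ is ample, $S_t$ has a
unique K\"ahler--Einstein metric with Einstein constant $-1$ \cite{Au,Y}. It is
$\tau$-invariant by uniqueness, and it depends smoothly on $t$ by the implicit
function theorem. Let $g_t$ be the induced metric on $X$.

An $SO(3)$-bundle over $X$ is determined by $w_2$ and $p_1$, and $w_2$ determines
$p_1$ modulo $4$ \cite{DWh}. For a bundle with a real structure we have
$c_2(V)=-2p_1(V_X)$. So the bundles $(V_t^\pm)_X$ for $t>0$ and $(V_0)_X$ are all
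isomorphic, with $w_2=w$ and $p_1=-6$. Let $P$ be their frame bundle.

By a), Proposition \ref{prop:dict} applies for every $t$. Items 1 and 2 follow
from it, together with b), c) and Lemma \ref{lem:sign}. It also gives the first
assertion of item 4. A solution on a bundle $P'$ as in item 4 would give a bundle
$V$ with $c_2(V)=-2p_1(P')\leq4$, which a) forbids.

For item 3, choose $\beta\neq0$ in $H^0(V_0\otimes K_{S_0})$ which is fixed by the
antilinear involution of this space. For $r\in\R$, the pair $(V_0,r\beta)$ gives a
solution $(A_r,B_r,0)$ on $P$. These pairs are mutually non-isomorphic, as $V_0$
has no non-trivial automorphism. By a), the section
$q:=\langle\beta,\beta\rangle$ of $K_{S_0}^2$ is not zero. For any compact form
one has $|\langle\beta,\beta\rangle|\leq|\beta|^2$ pointwise, so
$\|B_r\|_{L^2}^2$ is at least a fixed positive multiple of $r^2\int|q|$. \qed

\medskip
Corollary \ref{cor:count} is immediate from items 1, 2 and 4.

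\medskip
\noindent{\it Proof of Corollary \ref{cor:path}.}
Suppose that a solution for some $g'_s$ is fixed by a gauge transformation
$u\neq1$. The fixed vectors of $u$ form a parallel line subbundle of $\gP$, in
which $B$ takes its values. Then $[B.B]=0$, and \eqref{eq:split} shows that $A$ is
anti-self-dual and locally reducible, contrary to the hypothesis. So all
stabilizers are trivial. The parametrized moduli space is therefore the zero set
of a Fredholm section of index one over a Hilbert manifold with boundary. The
determinant line of the section is oriented, and the section is transverse over
$s=0,1$. If the zero set were compact, a small finite-dimensional perturbation
supported away from $s=0,1$ would turn it into a compact oriented one-manifold.
This would give $n(P,g_{-1})=n(P,g_1)$. \qed

\begin{remark}
We can identify the limit of the solutions in item 3. The pull-back of $B_r$ has
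no component along $\omega$, and the $K_{S_0}^2$-component of
$\langle B_r\otimes B_r\rangle$ is $r^2q$. Hence the $\Z/2$ harmonic form which
\cite[Th.~1.2]{T1} assigns to a sequence $r\to\infty$ is a non-zero constant
multiple of $\mathrm{Re}\sqrt q$. This form is branched. Otherwise $q$ would be
the square of a section $s$ of $K_{S_0}$, and the orthogonal complement of
$\beta/s$ would contain an isotropic rational section, contradicting a).

Every $g_t$ carries $\Z/2$ harmonic forms of this kind, one for each real conic.
So it is not their existence that distinguishes the metric $g_0$.
\end{remark}

\section{Proof of Theorem \ref{th:alg}}\label{sec:alg}

We first construct two bundles on a double octic from a symmetric $4\times4$
matrix of quadrics. We then show that there are no others of the same topological
type. Finally we let the matrix vary in a real family and follow the real
structures.

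Let $S$ be a double octic, $\iota$ its covering involution and $R=\{y=0\}$ the
ramification curve. Holomorphic bundles on $S$ are algebraic. We write $\K$ and
$\K_0$ for the function fields of $S$ and $\PP^2$, and $E_\K$ for the space of
rational sections of a bundle $E$. Sections of $\cO_S(n)$ are pulled back from
$\PP^2$ if $n\leq3$, and a section of $\cO_S(4)$ is the sum of a quartic form and
a multiple of $y$. For an orthogonal bundle $E$, the Riemann--Roch theorem and
Serre duality give
\begin{equation}\label{eq:RR}
\chi(E)=4\,\mathrm{rank}\,E-c_2(E),\qquad H^2(E)\cong H^0(E(1))^* .
\end{equation}

For an $SO(4,\C)$-bundle $G$, the Hodge star splits $\Lambda^2G$ into two
$SO(3,\C)$-bundles $\Lambda^\pm G$. We write $\xi=\xi_++\xi_-$ for the
corresponding decomposition of a two-vector. We have
\begin{equation}\label{eq:chern}
w_2(\Lambda^\pm G)=w_2(G),\qquad c_2(\Lambda^+G)+c_2(\Lambda^-G)=2c_2(G).
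\end{equation}
Conversely, any two $SO(3,\C)$-bundles $V,V'$ with the same $w_2$ arise as
$\Lambda^+G$ and $\Lambda^-G$. Indeed, $w_2(V)+w_2(V')$ is the obstruction to
lifting the structure group along the double cover
$SO(4,\C)\to SO(3,\C)\times SO(3,\C)$. The lift $G$ is unique, since
$H^1(S;\Z/2)=0$. If $V\cong V'$, it is $\cO\oplus V$.

\subsection{Two bundles from a symmetric matrix}

Let $\cN$ be a vector bundle of rank $n$ on $\PP^2$, with a nowhere vanishing
section $\varepsilon$ of $(\Lambda^n\cN)(4)$. Let $N$ be a symmetric bilinear form
on $\cN$ with $\det N=cf$, where $c\in\C^*$. Since $C$ is smooth, $N$ has corank
one along $C$. Near a point of $C$ there is thus a holomorphic frame
$e_1,\dots,e_n$ in which
\begin{equation}\label{eq:diag}
N=\mathrm{diag}(1,\dots,1,f).
\end{equation}
Let $\widehat\cN$ be the sheaf of meromorphic sections $v$ of $\pi^*\cN$, with at
most a simple pole along $R$ and no other poles, such that $N(v,u)$ is holomorphic
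for all local holomorphic sections $u$ of $\pi^*\cN$.

\begin{lemma}\label{lem:hat}
The sheaf $\widehat\cN$ is an $SO(n,\C)$-bundle, with
$\vol=\varepsilon/(\sqrt c\,y)$. The involution $\iota$ lifts to an isometry of
$\widehat\cN$ which sends $\vol$ to $-\vol$. If $G$ is an orthogonal bundle of
rank $n$ and $\pi^*\cN\to G$ is a homomorphism preserving the bilinear forms, then
$G\cong\widehat\cN$.
\end{lemma}

\begin{proof}
Away from $R$ we have $\widehat\cN=\pi^*\cN$. Near $R$, the sheaf $\widehat\cN$
has the orthonormal frame
\begin{equation}\label{eq:frame}
e_1,\ \dots,\ e_{n-1},\ e_n/y .
\end{equation}
This gives the first two assertions. The map $\pi^*\cN\to G$ is an isomorphism away
from $R$. Near $R$, complete the images of $e_1,\dots,e_{n-1}$ to an orthonormal
frame of $G$ by a section $e'$. The image of $e_n$ is $ae'$ with $a^2=y^2$. So
$e'=\pm e_n/y$, and $G\cong\widehat\cN$.
\end{proof}

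\begin{proposition}\label{prop:two}
Let $M$ be a symmetric $4\times4$ matrix of quadratic forms with $\det M=cf$,
where $c\neq0$. Regard it as a form on $\cN=\cO(-1)^4$, and put $G=\widehat\cN$
and $V^\pm=\Lambda^\pm G$. Then
\begin{enumerate}
\item $V^-\cong\iota^*V^+$ and $\pi_*V^\pm\cong\cO(-2)^6$. Consequently
$H^i(V^\pm)=0$ for all $i$, $H^0(V^\pm(1))=0$, and $c_2(V^\pm)=c_2(G)=12$.
\item $V^+$ and $V^-$ are not isomorphic.
\item The class $w_2(V^\pm)$ is different from $0$ and from $H$ modulo $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The lift of $\iota$ reverses the orientation of $G$, so it exchanges $V^+$ and
$V^-$. Hence $v\mapsto v+\iota v$ identifies $\pi_*V^\pm$ with the
$\iota$-invariant part of $\pi_*\Lambda^2G$. In the frame \eqref{eq:frame}, the
sections $e_i\wedge e_j$ with $i,j\leq3$ are invariant, and the sections
$e_i\wedge e_4/y$ are anti-invariant. So the invariant part is generated by the
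$e_i\wedge e_j$ with $i,j\leq4$, and it equals $\Lambda^2\cN=\cO(-2)^6$. The rest
of item 1 follows from \eqref{eq:RR} and \eqref{eq:chern}.

If $V^+\cong V^-$, then $G\cong\cO\oplus V^+$ has a non-zero section. But $M$
embeds $G$ equivariantly in $\pi^*\cN^\vee=\cO_S(1)^4$, so every section of $G$ is
$\iota$-invariant. By \eqref{eq:frame}, an invariant section of $G$ is a section of
$\cN=\cO(-1)^4$, and so it vanishes. This proves item 2.

If $w_2(V^+)\equiv H$, then $p_1\equiv H^2=2$ modulo $4$, whereas $p_1=-12$. If
$w_2(V^+)=0$, then $V^+=\Sym^2E$ for an $SL(2,\C)$-bundle $E$ with $c_2(E)=3$. We
have $H^0(E)=0$ because $H^0(V^+)=0$. Thus $H^2(E(1))=0$, and
$h^0(E(1))\geq\chi(E(1))=5$. Choose a five-dimensional subspace
$U\subset H^0(E(1))$, and consider the product map
\[ U\otimes U\longrightarrow H^0(V^+(2))\cong\C^6 . \]
Its kernel has codimension at most $6$, so it meets the eight-dimensional Segre
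variety in $\PP(U\otimes U)$. This is absurd, since the product of two non-zero
sections of $E(1)$ is non-zero.
\end{proof}

\subsection{There are no other bundles}

In this subsection we assume that $\Pic S=\Z H$. We call an orthogonal bundle $E$
\emph{anisotropic} if $\langle v,v\rangle\neq0$ for all non-zero $v\in E_\K$. The
form is then non-degenerate on every subspace of $E_\K$.

\begin{lemma}\label{lem:aniso}
Let $V$ be an $SO(3,\C)$-bundle with $w_2(V)$ different from $0$ and from $H$
modulo $2$. Then $V$ is anisotropic and stable, and $c_2(V)\geq6$.
\end{lemma}

\begin{proof}
An isotropic rational section spans an isotropic line subbundle of $V$ outside a
finite set, and this line bundle extends to some $L\in\Pic S$. Outside the finite
set, the structure group reduces to a Borel subgroup, so that
$w_2(V)\equiv c_1(L)$ there. Removing finitely many points does not change
$H^2(S;\Z/2)$. Hence $w_2(V)$ is $0$ or $H$, contrary to the hypothesis. So $V$ is
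anisotropic.

If $0\neq v\in H^0(V)$, then $\langle v,v\rangle$ is a non-zero constant. So
$v^\perp$ is an $SO(2,\C)$-bundle, which is a sum of two isotropic line bundles.
This is impossible, so $H^0(V)=0$. Since $\Pic S=\Z H$, every subsheaf of rank one
then has negative degree. As $V\cong V^\vee$ has rank three, the same holds for
subsheaves of rank two, and $V$ is stable.

The map $v\mapsto\langle v,v\rangle$ from $H^0(V(1))$ to $H^0(\cO_S(2))\cong\C^6$ is
given by six quadratic forms without a common non-trivial zero. Therefore
$h^0(V(1))\leq6$. By \eqref{eq:RR}, $12-c_2(V)\leq h^0(V(1))\leq6$.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $V^\pm$ be as in Proposition \ref{prop:two}. Every $SO(3,\C)$-bundle $V'$ with
$w_2(V')=w_2(V^+)$ and $c_2(V')=12$ is isomorphic to $V^+$ or to $V^-$.
\end{proposition}

\begin{proof}
Write $V=V^+$, and suppose that $V'\not\cong V$. Let $G$ now denote the
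$SO(4,\C)$-bundle with $\Lambda^+G=V$ and $\Lambda^-G=V'$. We show in four steps
that $G$ also comes from a symmetric matrix of quadrics.

\medskip
\underline{Step 1}: \emph{$G$ is anisotropic, $H^0(G)=0$ and $h^0(G(1))\geq4$.}
For $\xi=u\wedge v$ we have $\xi\wedge\xi=0$, so
\begin{equation}\label{eq:pm}
\langle\xi_+,\xi_+\rangle=\langle\xi_-,\xi_-\rangle
=\tfrac12\bigl(\langle u,u\rangle\langle v,v\rangle-\langle u,v\rangle^2\bigr).
\end{equation}
A non-zero isotropic vector of $G_\K$ lies in a hyperbolic plane. The orthogonal
complement of that plane has square discriminant, so it is hyperbolic too. Then
$G_\K$ contains a totally isotropic plane, and \eqref{eq:pm} produces a non-zero
isotropic vector in $V_\K$ or $V'_\K$. This contradicts Lemma \ref{lem:aniso}.
Hence $G$ is anisotropic, and \eqref{eq:pm} shows that
\begin{equation}\label{eq:nonzero}
(u\wedge v)_+\neq0\quad\text{whenever $u,v\in G_\K$ are independent over $\K$.}
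\end{equation}

A non-zero section $u$ of $G$ would have constant non-zero square. This would give
$G=\cO\oplus u^\perp$ and $V\cong u^\perp\cong V'$. So $H^0(G)=0$. By
\eqref{eq:chern} we have $c_2(G)=12$, and \eqref{eq:RR} gives
$h^0(G(1))\geq\chi(G)=4$.

\medskip
\underline{Step 2}: \emph{Any three sections of $G(1)$ which are independent over
$\C$ are independent over $\K$.} Suppose not, and let $F\subset G(1)$ be the
saturation of the subsheaf which they generate. It is reflexive, hence locally
free, and it has rank $k=1$ or $2$. Write $\det F=\cO(n)$. Some $k$ of the
sections give an injection $\cO^k\to F$, so $n\geq0$. If $n=0$, this injection is
an isomorphism, which is impossible as $h^0(F)\geq3$. Thus $n\geq1$.

If $k=1$, we get a non-zero section of $G$, contradicting Step 1. If $k=2$, the
composite
\[ \cO(n)=\Lambda^2F\longrightarrow(\Lambda^2G)(2)\longrightarrow V(2) \]
is non-zero by \eqref{eq:nonzero}. As $n\geq1$, we get $H^0(V(1))\neq0$,
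contradicting Proposition \ref{prop:two}.

\medskip
\underline{Step 3}: \emph{Some four sections of $G(1)$ are independent over $\K$.}
Otherwise, by Step 2, all sections of $G(1)$ lie in a saturated subsheaf $F$ of
rank three. Write $\det F=\cO(n)$, and choose a four-dimensional subspace
$U\subset H^0(G(1))$.

If $n\leq1$, then $h^0(\cO_S(n))\leq3$, so the map $\Lambda^3U\to H^0(\det F)$ has
a kernel. Every element of $\Lambda^3U$ is decomposable, and this contradicts
Step 2.

If $n\geq2$, then the map $\det F\to(\Lambda^3G)(3)\cong G(3)$ is a non-zero
section of $G(3-n)$ which is orthogonal to $F$. Multiplying by a form of degree
$n-2$, we obtain a non-zero section of $G(1)$ orthogonal to $F$. This section lies
in $F$, so it is isotropic, contradicting Step 1.

\medskip
\underline{Step 4}: Let $u_1,\dots,u_4$ be as in Step 3, and let $U$ be their span
over $\C$. Their Gram matrix $M'=(\langle u_i,u_j\rangle)$ has entries in
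$H^0(\cO_S(2))$, so it is a symmetric matrix of quadratic forms on $\PP^2$. Define
a non-zero section $s$ of $\cO_S(4)$ by $u_1\wedge\dots\wedge u_4=s\,\vol$. Then
$s^2=\det M'$ is $\iota$-invariant. Hence $s$ is either a quartic form on $\PP^2$
or a multiple of $y$.

Suppose that $s$ is a quartic form. Trivialize $\cO(1)$ generically by $x_0$. The
matrix of the Hodge star in the basis $u_i\wedge u_j$ of $\Lambda^2G_\K$ is a
rational function of $M'$ and $s$, so its entries lie in $\K_0$. The vectors
$\xi_+$ with $\xi\in\Lambda^2U$ therefore span a three-dimensional vector space
over $\K_0$. On the other hand, $\pi_*V(2)\cong\cO^6$, so sections of $V(2)$ which
are independent over $\C$ are independent over $\K_0$. It follows that the
$\C$-linear map
\[ \Lambda^2U\longrightarrow H^0(V(2)),\qquad\xi\mapsto\xi_+ \]
has rank at most three. Its kernel then meets the Pl\"ucker quadric in
$\PP(\Lambda^2U)=\PP^5$, which contradicts \eqref{eq:nonzero}.

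So $s$ is a non-zero multiple of $y$, and $\det M'$ is a non-zero multiple of $f$.
The sections $u_i$ define a map $\cO_S(-1)^4\to G$ which pulls the bilinear form of
$G$ back to $M'$. By Lemma \ref{lem:hat}, $\iota$ lifts to an
orientation-reversing isometry of $G$. Therefore
\[ V'=\Lambda^-G\cong\iota^*\Lambda^+G=\iota^*V^+\cong V^- . \qedhere \]
\end{proof}

\subsection{The real family}

Let $M$ be a symmetric $4\times4$ matrix of quadratic forms, and let $\ell$ be a
column of four linear forms. For $t\in\C$, consider the symmetric form
\begin{equation}\label{eq:Nt}
N_t=\begin{pmatrix}M&\ell\\ \ell^T&t\end{pmatrix}
\quad\text{on}\quad\cN=\cO(-1)^4\oplus\cO .
\end{equation}
Its determinant is the octic form
\[ f_t:=\det N_t=t\det M-\ell^T\adj(M)\,\ell . \]
The following is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:generic}
There exist $M$ and $\ell$ with real coefficients such that the entries of $\ell$
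have no common zero on $\PP^2$, and such that, for every $t\in[-1,1]$, the form
$f_t$ is negative on $\R^3\setminus0$, the curve $f_t=0$ is smooth, and the double
octic $S_t=\{y^2=f_t\}$ has $\Pic S_t=\Z H$.
\end{proposition}

\noindent{\it Proof of Theorem \ref{th:alg}.}
Fix such $M$ and $\ell$. Lemma \ref{lem:hat}, applied to $N_t$, gives an
$SO(5,\C)$-bundle $\cW_t$ on $S_t$. The frames \eqref{eq:frame} can be chosen to
depend holomorphically on $t$, so the $\cW_t$ form a smooth family, also through
$t=0$. The form $N_t$ is real, so complex conjugation on $\cN$ induces a real
structure $\hat\tau$ on $\cW_t$, which fixes $\vol=\varepsilon/y$. The oriented
real bundle $W:=(\cW_t)_X$ of rank five is independent of $t$ up to isomorphism.
We define
\[ w:=w_2(W). \]
Let $e$ be the section of $\cW_t$ given by the summand $\cO$ of $\cN$. It is fixed
by $\hat\tau$, and $\langle e,e\rangle=t$. It vanishes nowhere, because its
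products with the first four summands are the entries of $\ell$.

\medskip
\emph{Items a) and b).} Let $t\neq0$. The orthogonal complement of $e$ in $\cN$ is
a copy of $\cO(-1)^4$, on which $N_t$ is given by
\[ M_t=M-t^{-1}\ell\ell^T,\qquad\det M_t=t^{-1}f_t . \]
So $\cW_t=G_t\oplus\cO e$, where $G_t$ is the bundle which Proposition
\ref{prop:two} attaches to $M_t$. Put $V_t^\pm=\Lambda^\pm G_t$. Then
$w_2(V_t^\pm)=w_2(\cW_t)=\tilde w$ and $c_2(\cW_t)=12$. By Proposition
\ref{prop:two}, $\tilde w$ is different from $0$ and from $H$ modulo $2$. This is a
topological statement, so it holds on $S_0$ as well. Now a) is Lemma
\ref{lem:aniso}, and b) follows from Propositions \ref{prop:two} and
\ref{prop:unique}.

\medskip
\emph{Item c).} The involution $\hat\tau$ preserves $G_t$. By Lemma
\ref{lem:hat}, the volume form of $G_t$ is
\[ \vol=\sqrt t\;\varepsilon'/y , \]
where $\varepsilon'$ is the standard section of $\Lambda^4(\cO(-1)^4)(4)$. The
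section $\varepsilon'/y$ is fixed by $\hat\tau$, and $\hat\tau$ is antilinear.
Hence $\hat\tau$ fixes $\vol$ if $t>0$, and sends it to $-\vol$ if $t<0$.

If $t>0$, it follows that $\hat\tau$ induces real structures on $V_t^\pm$. The
bundle $(G_t)_X$ is oriented, $W\cong(G_t)_X\oplus\underline\R$, and
$(V_t^\pm)_X=\Lambda^\pm(G_t)_X$. So $w_2((V_t^\pm)_X)=w$.

If $t<0$, then $\hat\tau$ exchanges $V_t^+$ and $V_t^-$. Composing it with a real
structure on either bundle would give a holomorphic isomorphism
$V_t^+\cong V_t^-$, contrary to Proposition \ref{prop:two}.

\medskip
\emph{Item d).} At $t=0$ the section $e$ is isotropic and nowhere zero. Thus
$E:=e^\perp/\cO e$ is an orthogonal bundle of rank three with a real structure. Let
$V_0:=\Lambda^2E$ be its adjoint bundle, which is an $SO(3,\C)$-bundle with a real
structure. Since $S_0$ is simply-connected, $\det E$ is trivial and $V_0\cong E$ as
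holomorphic bundles. In particular $c_2(V_0)=c_2(\cW_0)=12$.

Choose a $\hat\tau$-invariant compact form of $\cW_0$, with conjugation $\kappa$.
The sections $e$ and $\kappa e$ span a non-degenerate plane bundle, and its
orthogonal complement is identified with $E$. The real part of the plane bundle is
spanned by $e+\kappa e$ and $\sqrt{-1}\,(e-\kappa e)$, on which $\hat\tau$ acts by
$+1$ and $-1$ respectively. Therefore
\[ W\cong E_X\oplus\underline\R\oplus\mathcal I , \]
where $\mathcal I$ is the real line bundle of the covering $S_0\to X$. Put
$a=w_1(\mathcal I)$. As $W$ is orientable, $w_1(E_X)=a$, and so
$w=w_2(E_X)+a^2$. On the other hand $(V_0)_X=\Lambda^2E_X\cong E_X\otimes\mathcal I$,
whose second Stiefel--Whitney class is $w_2(E_X)+2a^2+3a^2=w$.

Finally, the four linear forms $\ell_i$ satisfy a non-trivial relation
$\sum c_i\ell_i=0$ with constant coefficients. The vector $(c_1,\dots,c_4,0)$ is a
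section of $\cN(1)$ which is orthogonal to $e$ and not proportional to $e$. It
gives a non-zero section of $E(1)\cong V_0\otimes K_{S_0}$. \qed

\appendix

\section{The choice of the family}\label{app}

Here we prove Proposition \ref{prop:generic}. We need the Picard number to be one
along a whole real interval. For this we show that it jumps only in codimension at
least two. The first lemma follows the method of Green \cite{Gr} for surfaces in
$\PP^3$.

\begin{lemma}\label{lem:NL}
In the space of smooth octic forms $f$, those for which $\Pic S\neq\Z H$ lie in a
countable union of locally closed complex submanifolds of codimension two.
\end{lemma}

\begin{proof}
Let $J=\C[x_0,x_1,x_2]/(\partial_0f,\partial_1f,\partial_2f)$ be the graded
Jacobian ring. By Macaulay's theorem, $J_{18}\cong\C$, and the pairings
$J_k\times J_{18-k}\to J_{18}$ are perfect. The primitive cohomology of $S$ is
given by
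\[ H^{2-p,p}_{\mathrm{prim}}(S)\cong J_{8p+1}, \]
and the derivative of the Hodge filtration in the direction of an octic form $h$ is
multiplication by $h$, up to non-zero constants. This is Griffiths' description
\cite[Ch.~6]{Vo} for the surface $z^8=f$ in $\PP^3$, restricted to the part
invariant under $z\mapsto\sqrt{-1}\,z$; see also \cite{St}.

The group $\Pic S$ is torsion-free, and $H$ is indivisible because $H^2=2$. So if
$\Pic S\neq\Z H$, there is a non-zero integral class $\lambda$ of type $(1,1)$
orthogonal to $H$. We regard it as an element of $J_9$. Near $f$, the locus where
$\lambda$ stays of type $(1,1)$ is the zero set of a holomorphic map to $\C^3$,
whose derivative at $f$ is $h\mapsto h\lambda\in J_{17}$. As there are only
countably many integral classes, it suffices to show that this derivative has rank
at least two.

Its transpose is the multiplication map $\lambda:J_1\to J_{10}$. If the rank were at
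most one, then two independent linear forms would annihilate $\lambda$. Let $p$ be
their common zero. The functional $u\mapsto u\lambda\in J_{18}$ on forms $u$ of
degree nine is non-zero, and it vanishes on all forms which vanish at $p$. So it is
a non-zero multiple of evaluation at $p$. But it also vanishes on the Jacobian
ideal. Hence $p$ is a singular point of $C$, a contradiction.
\end{proof}

The triples $(M,\ell,t)$ form the vector space $H^0(\PP^2,\Sym^2\cN^\vee)$, where
$\cN=\cO(-1)^4\oplus\cO$.

\begin{lemma}\label{lem:sub}
The map $\det:H^0(\Sym^2\cN^\vee)\to H^0(\cO(8))$ is a submersion at every $N$ for
which $\det N=0$ is a smooth curve.
\end{lemma}

\begin{proof}
Consider J\'ozefiak's complex \cite{Jo}
\[ 0\longrightarrow\Lambda^2\cN\longrightarrow\mathfrak{sl}(\cN)\longrightarrow
\Sym^2\cN^\vee\longrightarrow\cO(8)\longrightarrow0 , \]
whose maps are $\xi\mapsto\xi N$, $Y\mapsto NY+Y^TN$ and $Q\mapsto\tr(\adj(N)Q)$.
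On global sections, the last map is the derivative of $\det$ at $N$.

The complex is exact on each fibre. Indeed, $N$ has corank at most one, so we may
take $N=\mathrm{diag}(1,1,1,1,c)$ with $c\in\C$. The first map is then injective and
the last is surjective. The fourteen entries of $NY+Y^TN$ other than the $(5,5)$
entry can be prescribed arbitrarily. As the ranks of the four terms are $10$, $24$,
$15$ and $1$, exactness follows.

The bundle $\Lambda^2\cN=\cO(-2)^6\oplus\cO(-1)^4$ has $H^2=0$. The bundle
$\mathfrak{sl}(\cN)$ is a summand of a sum of line bundles, so it has $H^1=0$. Hence
the kernel of the last map has $H^1=0$, and that map is surjective on global
sections.
\end{proof}

\noindent{\it Proof of Proposition \ref{prop:generic}.}
Let $\mathcal U$ be the set of real pairs $(M,\ell)$ such that $M(x)$ is positive
definite for all $x\in\R^3\setminus0$, the entries of $\ell$ have no common zero on
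$\PP^2$, and the curve $f_0=0$ is smooth. It is open.

To see that $\mathcal U$ is not empty, take $\ell=(x_0,x_1,x_2,0)^T$. Then $f_0$ is,
up to a constant, the discriminant of the restriction of $M$ to the rank three
bundle $\mathcal K=\ker(\ell:\cO(-1)^4\to\cO)$. These restrictions generate
$\Sym^2\mathcal K^\vee$ at every point. By Bertini's theorem, the restriction of a
general $M$ is transverse to the stratification by rank. Forms of corank at least
two have codimension three, so they do not occur over $\PP^2$, and the discriminant
curve is smooth. The positive definite real matrices $M$ form a non-empty open
subset of the real ones, so they are Zariski dense, and some of them are general.

Let $m$ be the dimension of the space of triples $(M,\ell,t)$. By Lemmas
\ref{lem:NL} and \ref{lem:sub}, the triples for which $f_t$ is smooth and
$\Pic S_t\neq\Z H$ lie in countably many complex submanifolds $Y\subset\C^m$ of
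codimension two. Each $Y\cap\R^m$ is a countable union of real analytic
submanifolds. Their tangent spaces $T$ satisfy $T\oplus\sqrt{-1}\,T\subset TY$, so
they have dimension at most $m-2$. Their images under the projection
$\R^m\to\R^{m-1}$ which forgets $t$ therefore have measure zero. Choose
$(M,\ell)\in\mathcal U$ outside these images.

The form $f_0=-\ell^T\adj(M)\,\ell$ is negative on $\R^3\setminus0$, since
$\adj(M)$ is positive definite there. So there is $\delta>0$ such that $f_t$ is
negative on $\R^3\setminus0$ and defines a smooth curve for all
$t\in[-\delta,\delta]$. By our choice, $\Pic S_t=\Z H$ for all these $t$. Replacing
$\ell$ by $\ell/\sqrt\delta$ turns $f_t$ into $\delta^{-1}f_{\delta t}$, so we may
take $\delta=1$. \qed

\end{document}
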